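\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}

\numberwithin{equation}{section}
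\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}
\title[Integral First Homology of Picard Modular Varieties]{The Basic Locus and the Integral First Homology of Picard Modular Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the integral first homology, away from the level, of the non-compact unitary Shimura varieties of signature $(n-1,1)$ with $n\geq 5$: at principal level $N$ it has no $\ell$-torsion for any prime $\ell\nmid 6N$. The main step is a classification of the regular one-forms on these varieties in characteristic $\ell$. All of them are reductions of theta series. To pass from forms to homology, we use the Bruhat--Tits stratification of the basic locus to control the Galois action on torsion classes.
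\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{} This paper applies the geometry of the special fibers of unitary Shimura varieties to their cohomology with integral coefficients. In signature $(n-1,1)$, the basic locus is a union of Deligne--Lusztig varieties whose incidences are recorded by a building. This Bruhat--Tits (BT) stratification was found by Vollaard \cite{Vol} and Vollaard--Wedhorn \cite{VW} at inert primes. At ramified primes it is due to Rapoport--Terstiege--Wilson \cite{RTW}, Wu \cite{Wu} and He--Luo--Shi \cite{HLS}, and for the regular models at vertex level to Zachos--Zhao \cite{ZZ}. The purpose of such descriptions is to compute global invariants of the Shimura variety. We consider one of the most basic of these, the first homology group.

With complex coefficients the answer is known. Kazhdan \cite{Kaz1}, Shimura \cite{Shi} and Borel--Wallach \cite{BW} constructed holomorphic one-forms from the Weil representation. These theta series and their conjugates span $H^1$, by Gelbart--Rogawski \cite{GR} for surfaces and by Bergeron--Millson--Moeglin \cite{BMM} and Liu \cite{Liu} in higher dimension. The proofs use the trace formula or automorphic $L$-functions, and give no information on torsion.

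The general vanishing theorems for torsion do not settle the question either. Lan--Suh \cite{LS} require local systems of sufficiently regular weight. Emerton--Gee \cite{EG}, Boyer \cite{Boy} and Caraiani--Scholze \cite{CS} localize at a system of Hecke eigenvalues that is generic or has large Galois image. Their results restrict the eigenvalues of a torsion class in $H_1$, but do not say whether such classes exist. Here we show that, apart from $2$, $3$ and the primes dividing the level, they do not.

\subsection{} To state the results, let $E\subset\CC$ be an imaginary quadratic field of discriminant $d_E$. Let $V$ be a hermitian space over $E$ of signature $(n-1,1)$, with $n\geq5$, and let $L\subset V$ be an integral $O_E$-lattice. Fix a positive multiple $N$ of $d_E$ such that $L[1/N]$ is self-dual. Put $G=\SU(V)$ and let $\Gamma(N)\subset G(\QQ)$ be the principal congruence subgroup of level $N$ of $L$. Every congruence subgroup contains a group of this form. Let $X(N)$ be the quotient of the complex $(n-1)$-ball by $\Gamma(N)$, and $\Xb(N)$ its toroidal compactification. Our main result, proved in \S\ref{Final}, is the following.

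\begin{Theorem}\label{MainIntro}
The group $H_1(\Gamma(N),\ZZ)$ has no $\ell$-torsion for any prime $\ell\nmid 6N$.
\end{Theorem}

Fix such a prime $\ell$ and an isomorphism $\CC\simeq\overline{\QQ}_\ell$. Put $R=\overline{\ZZ}_\ell$ and $k=\overline{\FF}_\ell$. Then $\Xb(N)$ has a smooth projective model over $R$. Let $S$ be the set of primes dividing $N$, and let $\Delta$ be the group of elements of norm one in $O_E[1/N]^\times$. In \S\ref{Final} we define a finite set $I$ and, for each $i\in I$, a Weil representation $\omega_i$ of $G(\QQ_S)\times\Delta$ over $R$.

\begin{Theorem}\label{ThetaIntro}
Theta series induce a $G(\QQ_S)$-equivariant isomorphism
\[
\bigoplus_{i\in I}(\omega_i\otimes_R k)_\Delta\ \xrightarrow{\ \sim\ }\ \varinjlim_j H^0\bigl(\Xb(N^j)_k,\Omega^1\bigr),
\]
where the subscript $\Delta$ denotes coinvariants. In particular, every regular one-form on $\Xb(N)_k$ is the reduction of a theta series.
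\end{Theorem}

Write $\calM(N)$ for the PEL moduli space which has $X(N)$ as a geometric component.

\begin{Corollary}\label{CorIntro}
\begin{enumerate}
\item If $\Gamma\subset G(\QQ)$ contains $\Gamma(N)$ with finite index, then every torsion prime of $H_1(\Gamma,\ZZ)$ divides $6N[\Gamma:\Gamma(N)]$.
\item Every torsion prime of the N\'eron--Severi group of $\Xb(N)$ divides $6N$. Every abelian \'etale cover of $\Xb(N)$ of degree prime to $6N$ comes from the Albanese variety.
\item Let $p\nmid 2N\ell$ be inert in $E$, and let $\calM^{\rm ss}$ be the basic locus of $\calM(N)$ over $\overline{\FF}_p$. Then
\[
H^1(\calM^{\rm ss},\FF_\ell)\simeq H^1(\calM(N)(\CC),\ZZ)\otimes\FF_\ell.
\]
\end{enumerate}
\end{Corollary}

These results have definite limits. We prove nothing about the primes dividing $6N$, about higher degrees, or about compact ball quotients, since the method needs a cusp. The level at the ramified primes is arbitrary, but the BT stratification that we use is the one at inert primes.

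The proof works in three characteristics. At a split prime $p$, the Hecke translates of a class in $H^1(\Xb(N),\FF_\ell)$ are detected on a curve. This shows that they span a representation of rank one in the sense of Howe \cite{Howe}. In characteristic $\ell$, Fourier--Jacobi expansions carry this property from $p$ to all other primes, and we then identify the one-forms with theta series. This controls only one step of the Hodge filtration, and it shows that any remaining torsion is unramified at $\ell$. Finally, the basic loci at inert primes impose a relation on the Galois action that no nonzero unramified module satisfies.

Several of these steps adapt known ideas. For complex automorphic forms, the propagation of minimality from one place to all places is due to Kazhdan \cite{Kaz2}; see also Gan--Savin \cite{GS}. Theorem \ref{ThetaIntro} is in the spirit of the theorem of Serre--Stark \cite{SS} on forms of weight $1/2$, and Proposition \ref{Newform} is an analogue of the main lemma of Atkin--Lehner theory. The study of \'etale covers through the supersingular locus goes back to Ihara \cite{Iha}.

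The paper is organized as follows. In \S\ref{Shimura} we recall the integral models and prove a connectedness result. In \S\ref{Basic} we use the BT stratification to study the Galois action. Section \ref{Local} contains the local representation theory, and \S\ref{Split} the argument at a split prime. In \S\ref{FJ} we study Fourier--Jacobi expansions modulo $\ell$. The main results are proved in \S\ref{Final}.

\section{Unitary Shimura varieties}\label{Shimura}
In this section we fix notation and collect the facts about integral models that we need.

\subsection{The groups}\label{Groups}
The letters $p$ and $q$ always denote primes different from $\ell$. Let $\A=\QQ_S\times\A^S$ be the ring of finite adeles away from $\ell$, and write $\Nm$ for the norm of $E/\QQ$. For $q\notin S$, the stabilizer $K_q\subset G(\QQ_q)$ of $L_q$ is hyperspecial. Put $K^S=\prod_{q\notin S}K_q$.

By strong approximation, we can choose isotropic vectors $e,f\in L[1/N]$ with $(e,f)=1$. Let $V_0$ be their orthogonal complement, $L_0=V_0\cap L[1/N]$ and $G_0=\SU(V_0)$. Let $P=MU$ be the stabilizer of the line $Ee$, where $U$ is the unipotent radical and $M$ also stabilizes $Ef$. Define $t:M\to\operatorname{Res}_{E/\QQ}\mathbb G_m$ by $\mu e=t(\mu)e$. Its kernel is $G_0$. It is surjective on points over $\QQ_q$, over $\ZZ_q$ for $q\notin S$, and over $\ZZ_{(\ell)}$. The group $U$ is a Heisenberg group. We identify its center $Z$ with $\mathbb G_a$ through $z\mapsto(v\mapsto v+z\sqrt{d_E}\,(v,e)e)$, so that
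\[
\mu z\mu^{-1}=\Nm(t(\mu))\,z.
\]

Since $n\geq5$, both $G(\QQ_q)$ and $G_0(\QQ_q)$ are isotropic for every $q$. Hence they have no proper noncentral normal subgroups \cite[\S7.2]{PR} and no proper open noncompact subgroups \cite{Pra}. We use both facts freely.

\subsection{Integral models}\label{Models}
Let $N'$ be a multiple of $N$. The PEL moduli space $\calM(N')$ for $\mathrm{GU}(V)$ with principal level $N'$ is smooth over $O_E[1/N']$. It has a smooth projective toroidal compactification $\Mb(N')$, and a normal projective minimal compactification $\calM(N')^*$ on which the Hodge line bundle $\calL$ is ample \cite{Lan}. One geometric component of $\calM(N')$ is $X(N')$. The others have the same form for other choices of $(V,L)$, so all our results apply to them too.

At an odd prime $p\nmid N'$, the special fiber has one Ekedahl--Oort stratum in each dimension $0,\dots,n-1$. The strata are smooth, each lies in the closure of the next, and the cusps belong to the open one. If $p$ splits, the stratum of dimension $i$ is the locus where the associated one-dimensional $p$-divisible group of height $n$ has \'etale rank $i$. If $p$ is inert, the basic locus is the union of the strata of dimension at most $(n-1)/2$; see \cite{BuW}. By Boxer \cite{Box} and Goldring--Koskivirta \cite{GK}, the closure of the $i$-th stratum in $\calM(N')^*$ carries a section $h_i$ of a positive power of $\calL$ whose nonvanishing locus is that stratum. We write $\Sigma$ for the closure of the one-dimensional stratum.

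\begin{Proposition}\label{Connected}
Let $O$ be the ring of integers of a finite extension of $\breve{\QQ}_p$, and let $\calX$ be a connected component of $\calM(N')_O$. Let $\calY\to\calX$ be finite and surjective, with $\calY$ normal and connected. Then the inverse image of $\Sigma$ in $\calY$ is nonempty and connected.
\end{Proposition}
\begin{proof}
Let $\calY^*$ be the normalization in $\calY$ of the minimal compactification $\calX^*$. Suitable powers of $h_2,\dots,h_{n-1}$ extend to $\calX^*$, and together with $p$ they cut out $\Sigma$ set-theoretically. The ring $\bigoplus_{j\geq0} H^0(\calY^*,\calL^j)$ is an excellent normal domain. So its completion at the vertex is a domain, of dimension $n+1$. By Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2}, at most $d-2$ equations cut out a nonempty connected subset of the punctured spectrum of a complete local domain of dimension $d$. We have $n-1$ equations, and the result follows.
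\end{proof}

\subsection{Comparison in degree one}
We need two consequences of integral $\ell$-adic Hodge theory.

\begin{Proposition}\label{Comparison}
Let $\calY,\calY'$ be smooth projective schemes over $W(k)$, with geometric generic fibers $Y,Y'$.
\begin{enumerate}
\item If a $\ZZ_{(\ell)}$-linear combination of pullbacks along morphisms $\calY'\to\calY$ vanishes on $H^1(Y,\FF_\ell)$, then it vanishes on $H^0(\calY_k,\Omega^1)$.
\item If every regular one-form on $\calY_k$ lifts to $\calY$, then inertia acts trivially on $H^2(Y,\ZZ_\ell)[\ell]$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Since $\ell\geq5$, the group $H^1_{\rm dR}(\calY/\ell^j)$ is a Fontaine--Laffaille module with $\mathrm{Fil}^1=H^0(\calY/\ell^j,\Omega^1)$. The Fontaine--Laffaille functor is exact and faithful, and it takes this module functorially to $H^1(Y,\ZZ/\ell^j)$; see \cite{FL,FM,Car}. This gives (1). The group in (2) is the cokernel of $H^1(Y,\ZZ_\ell)\to H^1(Y,\FF_\ell)$. By assumption its Fontaine--Laffaille module has $\mathrm{Fil}^1=0$, so it is unramified.
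\end{proof}

\section{The basic locus and the Galois action}\label{Basic}
In this section $p\nmid 2N$ is inert and $\FF=\overline{\FF}_p$. We show that classes in $H^1$ are detected on the one-dimensional BT strata, and we read off the action of Frobenius.

\subsection{Bruhat--Tits strata}
We recall the results of \cite{Vol,VW}. The basic locus $\calM^{\rm ss}\subset\calM(N)_\FF$ is a finite disjoint union of quotients $\Gamma_j\backslash\calN$ by free actions. Here $\calN$ is a connected component of the reduced Rapoport--Zink space. The group $\Gamma_j$ is the principal congruence subgroup of level $N$ in the special unitary group of a positive definite $O_E[1/p]$-lattice of rank $n$, self-dual away from $N$. (The multiplier and the determinant are trivial because $N\geq3$.)

The scheme $\calN$ is a locally finite union of closed strata $\calN_\Lambda$ indexed by vertex lattices. A nonempty intersection of strata is a stratum, and the order complex of the poset of strata is a Bruhat--Tits building. Each stratum is smooth, projective and irreducible. If it has dimension $d$, it is universally homeomorphic to the variety $Y_d$ of $d$-dimensional subspaces of $\FF^{2d+1}$ that are totally isotropic for
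\[
b(x,y)=\textstyle\sum x_iy_i^p.
\]
The smaller strata in $Y_d$ consist of the subspaces that contain a given $\FF_{p^2}$-rational isotropic subspace. The strata of dimension one are Fermat curves of degree $p+1$, each containing $p^3+1$ superspecial points.

\begin{Lemma}\label{Strata}
An $\FF_\ell$-torsor on $\calN$ that is trivial on every Fermat curve is trivial.
\end{Lemma}
\begin{proof}
We first show by induction on $d\geq2$ that the torsor is trivial on $Y_d$. Fix a rational point $W\in Y_d$. The locus
\[
H=\{W'\in Y_d: W'\cap W^\perp\neq0\}
\]
is a Pl\"ucker hyperplane section. Take $W'\in H$. The line $W^\perp/W$ is anisotropic, so $D:=W'\cap W^\perp$ lies in $W$. The image of $W'$ in $\FF^{2d+1}/W^\perp$ has dimension $d-\dim D$. Its left and right annihilators in $W$ contain $D$, so both are equal to $D$. These two annihilators differ by the $p^2$-Frobenius $\Phi$, since $b(y,x)^p=b(\Phi x,y)$. Hence $D$ is rational.

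It follows that $H$ is the union of the strata $\{W'\supset x\}\simeq Y_{d-1}$, where $x$ runs through the rational lines in $W$. They all pass through the point $W$, and their pairwise intersections are copies of $Y_{d-2}$, hence connected. By induction the torsor has a section on each of them through a chosen point above $W$. These sections glue to a section over $H$. A nontrivial $\FF_\ell$-torsor on $Y_d$ is an irreducible projective variety of dimension at least two, in which the inverse image of the ample divisor $H$ is connected. So the torsor is trivial on $Y_d$.

The sets of sections over the strata $\calN_\Lambda$ now form a local system on the building. The building is simply connected, so there is a compatible family of sections. It glues to a section over $\calN$.
\end{proof}

\begin{Proposition}\label{Fermat}
A class in $H^1(\Mb(N)_\FF,\FF_\ell)$ whose pullback to every Fermat curve vanishes is zero.
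\end{Proposition}
\begin{proof}
By Lemma \ref{Strata}, its restriction to $\Gamma_j\backslash\calN$ is given by a homomorphism $\Gamma_j\to\FF_\ell$. Since $n\geq5$, the special unitary group containing $\Gamma_j$ has rank at least two at $p$. For special unitary groups of hermitian forms in at least four variables over a quadratic extension, the congruence kernel in rank at least two is central \cite[Theorem 9.24]{PR}. It is then trivial, because $p$ is an isotropic finite place \cite[Theorems 2 and 3]{PrR}. So the profinite completion of $\Gamma_j$ is a product of pro-$q$ groups with $q\in S$ and of hyperspecial subgroups of $\SL_n$ and $\SU_n$. The latter are perfect. Hence the homomorphism is trivial.

Thus the class vanishes on $\calM^{\rm ss}\supset\Sigma$. By proper base change it extends over $\breve{\ZZ}_p$, and Proposition \ref{Connected} shows that it is zero.
\end{proof}

\subsection{The Galois action}
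Put $\mathbf H=H^1(\Mb(N)_{\overline\QQ},\FF_\ell)$, a representation of $\Gal(\overline\QQ/E)$.

\begin{Theorem}\label{Ramified}
No nonzero subquotient of $\mathbf H$ is unramified at all places of $E$ above $\ell$.
\end{Theorem}
\begin{proof}
Let $p\equiv-1\pmod N$ be an odd prime. It is inert, because $d_E\mid N$. A superspecial abelian variety has a model over $\FF_{p^2}$ with Frobenius $-p$, over which all its endomorphisms and polarizations are defined. The scalar $-p$ is central and congruent to $1$ modulo $N$. So, with this model as framing object, all the uniformization maps $\calN\to\calM(N)_\FF$ are defined over $\FF_{p^2}$.

Frobenius fixes the superspecial points of $\calN$. It therefore preserves each Fermat curve, since two of them meet in at most one point. Such a curve has genus $p(p-1)/2$ and at least $p^3+1$ rational points. So it attains the Weil bound, and Frobenius acts on its Jacobian as $-p$. By Proposition \ref{Fermat}, the geometric Frobenius of $\FF_{p^2}$ acts on $\mathbf H$ as $-p$.

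Let $\varepsilon$ be the cyclotomic character modulo $\ell$, and let $c$ be complex conjugation. By the Chebotarev theorem, $\sigma^2$ acts on $\mathbf H$ as $-\varepsilon(\sigma)^{-1}$ for every $\sigma\in\Gal(\overline\QQ/\QQ)$ that agrees with $c$ on $\QQ(\mu_N)$. Take $\sigma=c\tau$, with $\tau$ in an inertia group at $\ell$. Then $(c\tau c)\tau$ acts as $\varepsilon(\tau)^{-1}$. On a subquotient unramified above $\ell$, both $\tau$ and $c\tau c$ act trivially. Since $\varepsilon$ is ramified at $\ell$, that subquotient is zero.
\end{proof}

\section{Representations of rank one}\label{Local}
This section is local. Until \S\ref{Flatness} we fix a prime $q$ and write $G,P,U,\dots$ for the groups of $\QQ_q$-points. All representations are smooth, and they have coefficients in $k$ unless we say otherwise.

\subsection{Weil representations}\label{Weil}
Let $\psi$ be the standard additive character, of conductor $\ZZ_q$. For a representation $\pi$ of $Z$, let $J_q\pi$ be the kernel of the map $\pi\to\pi_Z$ to the coinvariants. The functor $J_q$ is exact. If $\pi$ is a representation of $G$ with $J_q\pi=0$, then $G$ acts trivially on $\pi$.

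We use the following standard facts \cite[Ch.~2]{MVW}. The usual formulas involve only roots of unity and powers of $q^{1/2}$. So the representations are defined over $R$, and the facts hold over $R$, $k$ and $\CC$. Let $a\in\QQ_q^\times$.
\begin{enumerate}
\item[(W1)] There is a Heisenberg representation $\rho_a$ of $U$ on which $Z$ acts by $\psi(az)$. Every representation of $U$ with this central character has the form $\rho_a\otimes W$, functorially. The representation $\rho_a$ extends uniquely to $G_0U$, and $G_0$ acts by the Weil representation of $V_0$.
\item[(W2)] The Weil representation $\omega_a$ of $G\times E_q^1$ has a mixed model $\calS(E_q)\otimes\rho_a$. Evaluation at $1$ is a $G_0U$-equivariant surjection $\ev:\omega_a\to\rho_a$. Put
\[
\kappa_\phi(\mu)=\ev(\mu\phi),\qquad \phi\in\omega_a,\ \mu\in M.
\]
Then $\phi\mapsto\kappa_\phi$ identifies $J_q\omega_a$ with the space of locally constant $G_0$-equivariant functions $M\to\rho_a$ that have compact support in $G_0\backslash M=E_q^\times$.
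\item[(W3)] The Weil representation of an orthogonal sum is the tensor product of those of the summands. For a hyperbolic plane it is $\calS(E_q)$, on which $\operatorname{diag}(q,q^{-1})$ acts by a dilation times a scalar. If $q$ splits, then for a space of dimension $r$ it is $\calS(\QQ_q^r)$, on which $E_q^1=\QQ_q^\times$ acts by dilations times a character.
\item[(W4)] Suppose that $q\notin S$ and that $y\in E_q^\times$ satisfies $a\Nm(y)\in\ZZ_q^\times$. Then there is a $K_q$-fixed vector $\phi_y\in\omega_a$ supported on $yO_{E,q}$, on which the units of $E_q^1$ act by scalars. If $t(\mu)=y$, then $\kappa_{\phi_y}(\mu)$ generates the line of $\mu U(\ZZ_q)\mu^{-1}$-fixed vectors in $\rho_a$.
\end{enumerate}
The action of $E_q^1$ is only canonical up to a character. The choice will not matter.

\subsection{The rank condition}\label{Rank}
Choose isotropic vectors $e',f'\in V_{0,q}$ with $(e',f')=1$. Let $P'$ be the stabilizer of the isotropic plane $F=E_qe+E_qe'$, and let $Z'$ be the center of its unipotent radical. Then $Z\subset Z'\subset G_0U$. The characters of $Z'$ correspond to the hermitian forms $T$ on $F$, and the restriction of $T$ to $Z$ is $\psi(T(e,e)z)$. We write $\pi_T$ for the twisted coinvariants.

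\begin{Definition}
A representation $\pi$ of $Z'$ has \emph{rank at most one} if $\pi_T=0$ whenever $\det T\neq0$.
\end{Definition}

Equivalently, $\pi$ is killed by the idempotents attached to the compact open subsets of $\{\det T\neq0\}$. Let $T_0$ be the form $x_1e+x_2e'\mapsto a\Nm(x_1)$. In the model of $\rho_a$ by functions on $E_q$ given by (W3), the group $Z'$ acts at each point through a $U$-conjugate of $T_0$, and at the origin through $T_0$. So $\rho_a$ has rank at most one, and the map $\rho_a\to(\rho_a)_{T_0}$ is evaluation at the origin.

\begin{Lemma}\label{Trivial}
Let $\pi$ be a representation of $G$ of rank at most one. Write its largest quotient on which $Z$ acts by $\psi(az)$ as $\rho_a\otimes W$. Then $G_0$ acts trivially on $W$.
\end{Lemma}
\begin{proof}
We have $Z'=(Z'\cap U)\times Z''$, where $Z''\subset G_0$ is the group of transvections along $e'$. Suppose that $W$ has nonzero coinvariants for a nontrivial character of $Z''$. Then $\pi_T\neq0$ for a form $T=a\Nm(x_1)+a'\Nm(x_2)$ with $a'\neq0$, a contradiction. So $Z''$ acts trivially on $W$, and hence so does its normal closure $G_0$.
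\end{proof}

\begin{Proposition}\label{Stable}
Let $\pi$ be a representation of $G$ of rank at most one, and let $\alpha:\pi\to\rho_a$ be $U$-equivariant. Then the subspace
\[
\pi^\alpha=\{w\in\pi:\alpha(gw)=0\text{ for all }g\in P\}
\]
is stable under $G$.
\end{Proposition}
\begin{proof}
By Lemma \ref{Trivial}, $\alpha$ is $G_0U$-equivariant. Let $\beta$ be its composite with $\rho_a\to(\rho_a)_{T_0}$. It factors through $\pi_{T_0}=(\rho_a)_{T_0}\otimes W$. Put $B=P\cap P'$. We have $P=G_0B$ and $U\subset B$, and a vector of $\rho_a$ is zero if all its $U$-translates vanish at the origin. Therefore
\[
\pi^\alpha=\{w:\beta(gw)=0\text{ for all }g\in B\}.
\]

Let $u(y)$, for $y\in E_q$, be the element of the Levi subgroup of $P'$ that fixes $e'$ and sends $e$ to $e+ye'$. Let $s\in G_0$ be given by $e'\mapsto qe'$ and $f'\mapsto q^{-1}f'$. Both fix $T_0$, and $su(y)s^{-1}=u(qy)$. The element $s$ acts on $\pi_{T_0}$ by a scalar, by (W3) and Lemma \ref{Trivial}. So $u(y)$ and $u(q^jy)$ act in the same way on $\pi_{T_0}$ for all $j$. By smoothness, they act trivially.

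Hence, for $w\in\pi^\alpha$, the locally constant function $g\mapsto\beta(gw)$ vanishes on $u(E_q)B$. This set is dense in $P'$. It follows that $\pi^\alpha$ is stable under $P'$. It is also stable under $P$, and these two groups generate $G$.
\end{proof}

\begin{Proposition}\label{Newform}
In the situation of Proposition \ref{Stable}, assume that $q\notin S$, and let $v\in\pi^{K_q}$. Suppose that $\alpha(\mu v)=0$ for all $\mu\in M$ with $a\Nm(t(\mu))\in\ZZ_q^\times$. Then $\alpha(\mu v)=0$ for all $\mu\in M$.
\end{Proposition}
\begin{proof}
For $z\in Z$ we have
\begin{equation}\label{Zaction}
\alpha(\mu(zv-v))=\bigl(\psi(a\Nm(t(\mu))z)-1\bigr)\,\alpha(\mu v).
\end{equation}
Since $Z(\ZZ_q)$ fixes $v$, we get $\alpha(\mu v)=0$ when $a\Nm(t(\mu))\notin\ZZ_q$. Together with the hypothesis, this shows that \eqref{Zaction} vanishes for all $\mu$ when $z\in q^{-1}\ZZ_q$. So the stabilizer of the image of $v$ in $\pi/\pi^\alpha$ strictly contains the maximal compact subgroup $K_q$, and it must be $G$. Thus \eqref{Zaction} vanishes for all $z$, which gives the claim.
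\end{proof}

\subsection{A flatness property}\label{Flatness}
Let $a\in\QQ^\times$ and put $\omega_{a,S}=\bigotimes_{q\in S}\omega_{a,q}$. We let $\Delta$ act through $E_S^1=\prod_{q\in S}E_q^1$, twisted by an arbitrary character. For $S'\subset S$, let $J_{S'}$ be the composite of the functors $J_q$ with $q\in S'$. For a given $q\in S$, let $s_1,s_2\in G(\QQ_q)$ be the elements $\operatorname{diag}(q,q^{-1})$ of the hyperbolic planes $\langle e,f\rangle$ and $\langle e',f'\rangle$.

\begin{Proposition}\label{Flat}
If $q\in S\setminus S'$, then $(J_{S'}\omega_{a,S})_\Delta$ is flat over $k[s_1^{\pm1},s_2^{\pm1}]$.
\end{Proposition}
\begin{proof}
Put $Y=J_{S'}\omega_{a,S}$ and $D=\langle s_1,s_2\rangle\times E_S^1$. For each split $r\in S$, let $u_r=(r,r^{-1})\in E_r^1$. Let $C\subset D$ be the free abelian group generated by $s_1$, $s_2$ and the $u_r$.

A nonzero Laurent polynomial in a dilation is injective on Schwartz functions, as one sees from the supports. So such a space of functions, and any stable subspace of it, is flat over the ring of Laurent polynomials. By (W3), the factor of $Y$ at a split prime $r\neq q$ is flat over $k[u_r^{\pm1}]$. The factor at $q$ is
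\[
\calS(E_q)\otimes\calS(E_q)\otimes\omega',
\]
where $\omega'$ is the Weil representation of a space of dimension $n-4\geq1$. The product of the first two spaces is flat over $k[s_1^{\pm1},s_2^{\pm1}]$. If $q$ splits, then $\omega'$ is a filtered colimit of free $k[u_q^{\pm1}]$-modules, so the whole factor is flat over $k[s_1^{\pm1},s_2^{\pm1},u_q^{\pm1}]$. Hence $Y$ is flat over $k[C]$.

Write $\Delta=\Delta_0\times\mu_E$ with $\Delta_0$ free, and put $C'=\langle s_1,s_2\rangle\times\Delta_0$. Both $C$ and $C'$ are discrete and cocompact in $D$. A twist by a character does not affect flatness, so we ignore it. The module $Y$ is the filtered union of its direct summands $Y^K$, where $K$ runs through the compact open subgroups of $E_S^1$ of pro-order prime to $\ell$. The groups $C$ and $C'$ embed in $D/K$ with finite index. Let $C''$ be their intersection there. Then $Y^K$ is flat over $k[C'']$.

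Every $k[C']$-module embeds in a module induced from $C''$, and the higher Tor groups of an induced module with $Y^K$ vanish. Since $k[C']$ has finite global dimension, dimension shifting shows that $Y^K$ is flat over $k[C']$. So $Y$ is flat over $k[C']$, and $Y_{\Delta_0}$ is flat over $k[s_1^{\pm1},s_2^{\pm1}]$. Finally, $Y_\Delta$ is a direct summand of $Y_{\Delta_0}$, because $\ell\nmid|\mu_E|$.
\end{proof}

\section{Reduction at a split prime}\label{Split}
In this section we verify the rank condition at one prime. For $A\in\{R,k,\CC\}$, put
\[
\Pi_A=\varinjlim_{N'}H^0(\Xb(N')_A,\Omega^1),
\]
where $N'$ runs through the multiples of $N$ prime to $\ell$. The transition maps are injective, and $G(\A)$ acts smoothly. We write $\Pi=\Pi_k$.

\begin{Proposition}\label{RankAtP}
Let $p\nmid 2N'$ be split in $E$. The $G(\QQ_p)$-subrepresentation of $\Pi$ generated by $H^0(\Xb(N')_k,\Omega^1)$ has rank at most one.
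\end{Proposition}
\begin{proof}
Choose $e',f'$ in $L_p$ and identify $G(\QQ_p)$ with $\SL_n(\QQ_p)$. Then $Z'(\ZZ_p)=1+\Hom(\ZZ_p^n/\ZZ_p^{n-2},\ZZ_p^2)$. Let $\epsilon$ be the sum of the idempotents of those characters of $Z'(\ZZ_p)$ that factor through $Z'(\FF_p)=M_2(\FF_p)$ and are given by an invertible matrix. It has coefficients in $\ZZ[1/p]$. The nondegenerate characters of $Z'$ form a single $P'$-orbit. So it suffices to show that $\epsilon g$ kills $H^0(\Xb(N')_k,\Omega^1)$ for all $g\in G(\QQ_p)$. By Proposition \ref{Comparison}(1), it is enough to prove that
\[
\epsilon g\,\xi=0\qquad\text{for all }\xi\in H^1(\Xb(N')_\CC,\FF_\ell).
\]
This can be checked on the open varieties.

We now work over $\breve{\ZZ}_p$. Put $\calM_0=\calM(N')$. Let $\calM_m\to\calM_0$ be the finite morphism that parametrizes Drinfeld level $p^m$ structures on the one-dimensional $p$-divisible group $\mathbb X$. The Hecke action of $G(\QQ_p)$ extends to the tower $(\calM_m)$; see \cite[III.4]{HT} and \cite{Man}. By smooth and proper base change, $\xi$ extends to a class on a component of $\calM_0$, and we extend it by zero to the other components. So $\xi'=\epsilon g\,\xi$ is defined in $H^1(\calM_m,\FF_\ell)$ for large $m$.

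Let $\Sigma_m\subset\calM_m$ be the reduced inverse image of $\Sigma$, and let $\Sigma_m^0$ be the finite set where $\mathbb X$ is connected. The complement of $\Sigma_m^0$ is a disjoint union of curves $\Sigma_H$. They are indexed by the kernel $H$ of the surjection $(\ZZ/p^m)^n\to\mathbb X^{\text{\'et}}[p^m]$, which is a direct summand of corank one. The map
\[
\bigoplus_HH^1_c(\Sigma_H,\FF_\ell)\longrightarrow H^1(\Sigma_m,\FF_\ell)
\]
is surjective. Given $H$, choose a direct summand $D\subset\ZZ_p^2$ of rank one whose image lies in $H$. The group $1+\Hom(\ZZ_p^n/\ZZ_p^{n-2},D)$ does not change the \'etale part of the level structure, so it acts trivially on the reduced curve $\Sigma_H$. Every character that occurs in $\epsilon$ is nontrivial on this group. Hence $\epsilon$ kills $H^1(\Sigma_m,\FF_\ell)$, and $\xi'$ vanishes on $\Sigma_m$.

Suppose that $\xi'$ is nonzero on the geometric component $X(N'p^m)$. It then defines a connected cover $Y\to X(N'p^m)$. For $O$ large enough, let $\calY\to\calX_m$ be the normalizations in $Y$ and in $X(N'p^m)$ of the relevant component of $\calM_{0,O}$. Then $\calY$ is the pullback of the torsor $\xi'$ to $\calX_m$. So the inverse image of $\Sigma$ in $\calY$ is a trivial $\FF_\ell$-torsor. This contradicts Proposition \ref{Connected}.
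\end{proof}

\section{Fourier--Jacobi expansions}\label{FJ}
The goal of this section is to extend the rank condition to all primes and to construct integral theta series.

\subsection{Expansions at a cusp}\label{Expansions}
We refer to \cite{Lan} and \cite[\S2]{How} for the following description. The boundary component of $\Xb(N')_R$ attached to the line $Ee$ is an abelian scheme $B$ with Lie algebra $L_0\otimes_{O_E}R$. Its formal neighborhood is that of the zero section in an anti-ample line bundle over $B$. So a function on this neighborhood is a series of homogeneous terms.

In the limit over $N'$, the spaces $\calH_{m,A}$ of homogeneous functions are indexed by the $m\geq0$ in $\ZZ_{(\ell)}$. With the right sign for $\sqrt{d_E}$, the group $Z(\A)$ acts on $\calH_{m,A}$ by $\psi(mz)$. The group $U(\A)M(\ZZ_{(\ell)})$ fixes the cusp and permutes these spaces. The $U(\A)$-orbit of the origin of $B$ consists of all torsion points of order prime to $\ell$.

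Let $\partial$ be the vector field that acts as multiplication by $m$ on $\calH_{m,A}$. For $\eta\in\Pi_A$ write
\[
\langle\eta,\partial\rangle=\sum_{m>0}c_m(\eta),\qquad c_m(\eta)\in\calH_{m,A}.
\]
The map $c_m$ is equivariant for $U(\A)$ and for those $\mu\in M(\ZZ_{(\ell)})$ with $\Nm(t(\mu))=1$. For any $\mu\in M(\ZZ_{(\ell)})$, the coefficients $c_m(\mu\eta)$ and $c_{m\Nm(t(\mu))}(\eta)$ correspond under an isomorphism.

We call $m$ \emph{admissible} if it is a positive element of $\ZZ_{(\ell)}^\times$. In that case, the classical theta functions identify $\calH_{m,\CC}$ with $\rho_m=\bigotimes'_q\rho_{m,q}$. One applies the theta distribution to a vector of $\rho_m$, completed by the Gaussian at infinity and by the $U(\ZZ_\ell)$-fixed vector at $\ell$. This identification is equivariant for $U(\A)G_0(\ZZ_{(\ell)})$. By (W1) we can scale it so that it matches the $R$-lattices on the two sides. Ample line bundles on abelian varieties have no higher cohomology, so we obtain $\calH_{m,k}=\rho_m\otimes k$ as well.

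\begin{Proposition}\label{Expansion}
If $\eta\in\Pi$ and $c_m(\eta)=0$ for all admissible $m$, then $\eta=0$.
\end{Proposition}
\begin{proof}
The group $\SU(Ee+Ef)\simeq\SL_2$ defines a modular curve of level prime to $\ell$, which meets $B$ at the origin. For $u\in U(\A)$, the pullback of $u\eta$ to this curve is a form of weight two. Its Fourier coefficients are the values of the $c_m(u\eta)$ at the origin, so it is killed by the theta operator. By Katz \cite{Katz}, a nonzero form with this property has weight $i(\ell-1)+j\ell$ for some $i,j\geq0$. Since $\ell\geq5$, the pullback is zero. The torsion points of order prime to $\ell$ are dense in $B_k$, so $\langle\eta,\partial\rangle=0$.

The Lie algebra of the universal abelian scheme splits under $O_E$ as $\calV_1\oplus\calV_{n-1}$, where the index is the rank. The Kodaira--Spencer map identifies the tangent bundle with $\calV_1\otimes\calV_{n-1}$. Near the cusp, the Raynaud extension is pulled back from $B$, and $\partial$ moves only the periods in its torus $\mathbb T$. So $\partial$ spans $\calV_1\otimes(\calV_{n-1}\cap\Lie\mathbb T)$; see \cite[III.9]{FC} and \cite[\S4.6]{Lan}.

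\emph{Case 1: $\ell$ splits in $E$.} On the ordinary locus, $\calV_{n-1}$ is the Lie algebra of a multiplicative group scheme of order $\ell^{n-1}$. So $\calV_{n-1}=\mathbb L\otimes\mathcal O$ for an $\FF_\ell$-local system $\mathbb L$ of rank $n-1$. The vectors $v\in\mathbb L$ such that $\eta$ kills $\calV_1\otimes v$ form a local subsystem. It is nonzero, because it contains the line given by $\mathbb T[\ell]$. The monodromy of $\mathbb L$ contains $\SL_{n-1}(\FF_\ell)$ by \cite[\S8.4]{Hida}. Hence the subsystem is all of $\mathbb L$, and $\eta=0$.

\emph{Case 2: $\ell$ is inert in $E$.} Take $v\in L_0$ with $(v,v)$ prime to $\ell$, and $u\in U(\A)$. Let $\eta'$ be the pullback of $u\eta$ to the Picard surface of $Ee+Ev+Ef$, which has good reduction at $\ell$. On this surface, the $\ell$-th power map $\calV_1^{\otimes\ell}\to\calV_2$ vanishes only at the superspecial points, and $\det\calV_2\simeq\calV_1$ up to torsion \cite{dSG}. Near the cusp, the image of this map is $\calV_2\cap\Lie\mathbb T$. So, away from a finite set, $\eta'$ is a section of
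\[
\calV_1^{-1}\otimes(\calV_2/\calV_1^{\otimes\ell})^{-1}.
\]
Up to torsion, the square of this line bundle is $\calL^{2-\ell}$. Since $\calL$ is ample on the minimal compactification, $\eta'=0$.

Each homogeneous component of $\eta$ kills $\partial$, so it is a one-form on $B_k$ with values in a line bundle. We have just shown that it kills the direction $v$ at every torsion point of order prime to $\ell$. These directions span $\Lie B_k$. Hence $\eta=0$.
\end{proof}

\begin{Corollary}\label{Integral}
A form $\eta\in\Pi_\CC$ lies in $\Pi_R$ if $c_m(\eta)\in\calH_{m,R}$ for all admissible $m$.
\end{Corollary}
\begin{proof}
Otherwise, a multiple of $\eta$ by a nonunit of $R$ is integral and has nonzero reduction. This contradicts Proposition \ref{Expansion}.
\end{proof}

\subsection{Propagation of the rank condition}

\begin{Proposition}\label{RankAll}
For admissible $m$, the map $c_m:\Pi\to\rho_m\otimes k$ is $G_0(\A)U(\A)$-equivariant. The representation $\Pi$ has rank at most one at every prime $q$.
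\end{Proposition}
\begin{proof}
Let $\eta\in\Pi$ have level $N'$, and let $\Pi'$ be the $G(\A)$-representation that it generates. Choose a split prime $p\nmid2N'$. Then $\Pi'$ has rank at most one at $p$, by Proposition \ref{RankAtP} applied to all levels prime to $p$.

Write the largest quotient of $\Pi'$ on which $Z(\A)$ acts by $\psi(mz)$ as $\rho_m\otimes W$. Then $c_m=1\otimes\lambda$ for a linear form $\lambda$ on $W$. This form is invariant under $G_0(\ZZ_{(\ell)})$ by \S\ref{Expansions}, and under $G_0(\QQ_p)$ by Lemma \ref{Trivial}. By strong approximation, the product of these two groups is dense in $G_0(\A)$. Since $W$ is smooth, $\lambda$ is $G_0(\A)$-invariant. This proves the first claim.

By Proposition \ref{Expansion}, the maps $c_m$ now embed $\Pi$ in $\prod_m\rho_m\otimes k$, equivariantly for $Z'(\QQ_q)$. Each factor has rank at most one, so the same holds for $\Pi$.
\end{proof}

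\subsection{Theta series}\label{Theta}
Let $a$ be admissible and put $\omega_a=\bigotimes'_q\omega_{a,q}$. Complete a vector $\phi\in\omega_a$ by the standard spherical vector at $\ell$, and at infinity by the vector-valued Schwartz function that produces holomorphic one-forms. The theta distribution then gives a nonzero $G(\A)$-equivariant map
\[
\theta_a:\omega_a\otimes\CC\longrightarrow\Pi_\CC;
\]
see \cite{Kaz1,Shi} and \cite[Ch.~VIII]{BW}. The forms extend over the boundary by the Koecher principle.

In the mixed model, $\theta_a(\phi)$ is a sum of closed holomorphic one-forms indexed by $x\in E$, and the term $x$ is homogeneous of degree $a\Nm(x)$. If this degree is admissible, the term vanishes unless $x\in O_{E,(\ell)}^\times$, because of the support of the vector at $\ell$. For such an $x$, choose $\mu_x\in M(\ZZ_{(\ell)})$ with $t(\mu_x)=x$. The term $x$ for $\phi$ is the translate by $\mu_x^{-1}$ of the term $1$ for $\mu_x\phi$.

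The term $1$ is the differential of an element of $\calH_{a,\CC}$ that depends only on $\ev(\phi)$, and does so $U(\A)$-equivariantly. So this element is a constant multiple of $\ev(\phi)$. The constant is nonzero, because $\theta_a\neq0$. Let $O^1$ be the group of elements of norm one in $O_{E,(\ell)}^\times$. After rescaling $\theta_a$, we obtain
\begin{equation}\label{ThetaFJ}
c_a(\theta_a\phi)=\sum_{x\in O^1}\mu_x^{-1}\ev(\mu_x\phi).
\end{equation}
Moreover, $c_m(\theta_a\phi)=0$ for admissible $m\notin a\Nm(O_{E,(\ell)}^\times)$. By Corollary \ref{Integral}, the map $\theta_a$ is defined over $R$, and we can reduce it to $k$.

The central elements $x\in O^1$ also preserve the theta distribution and permute its terms. They act by scalars on the chosen vectors at $\ell$ and at infinity. Let $x\star\phi$ denote the action of $x$ on $\omega_a$, multiplied by these scalars. Then
\begin{equation}\label{Star}
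\theta_a(x\star\phi)=\theta_a(\phi),\qquad \ev(x\star\phi)=\mu_x^{-1}\ev(\mu_x\phi).
\end{equation}
The second identity shows that the action $\star$ is defined over $R$.

\section{The first homology}\label{Final}
We now prove the results stated in the introduction.

\subsection{One-forms in characteristic $\ell$}
Consider the admissible numbers $a$ that have even valuation at every inert prime outside $S$. By the Hasse norm theorem, they form finitely many classes modulo $\Nm(O_{E,(\ell)}^\times)$. Choose a representative $a$ of each class. For each of them, consider the ideles $y\in(\A^S\otimes E)^\times$, modulo units, such that $a\Nm(y)$ is a unit. The group $O^1$ acts on these with stabilizer $\Delta$, and with finitely many orbits by the finiteness of the class number. Choose a representative $y$ of each orbit, and let $I$ be the resulting finite set of pairs $(a,y)$.

For $i=(a,y)\in I$, let $\phi_y$ be the tensor product of the vectors in (W4), and put
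\[
\omega_i=\omega_{a,S}\otimes\phi_y\subset\omega_a.
\]
The group $\Delta$ acts on $\omega_i$ by $\star$. Put $\Theta=\bigoplus_{i\in I}(\omega_i\otimes k)_\Delta$. By \eqref{Star}, the maps $\theta_a$ induce a $G(\QQ_S)$-equivariant map $\theta:\Theta\to\Pi^{K^S}$.

\begin{Proposition}\label{Depleted}
The map $J_S\theta:J_S\Theta\to J_S\Pi^{K^S}$ is an isomorphism.
\end{Proposition}
\begin{proof}
Consider the functions $\kappa:M(\A)\to\rho_a\otimes k$ that are equivariant under $G_0(\A)$. The group $O^1$ acts on them by $(x\star\kappa)(\mu)=\mu_x^{-1}\kappa(\mu_x\mu)$. For $\eta\in\Pi$, the function $\kappa_{a,\eta}(\mu)=c_a(\mu\eta)$ is of this kind by Proposition \ref{RankAll}, and it is $O^1$-invariant. By \eqref{ThetaFJ},
\begin{equation}\label{Periodize}
\kappa_{a,\theta_a\phi}=\sum_{x\in O^1}x\star\kappa_\phi.
\end{equation}

Let $i=(a,y)\in I$ and $\eta\in J_S\Pi^{K^S}$. Restrict $\kappa_{a,\eta}$ to the set of $\mu$ such that $t(\mu)/y$ is a unit outside $S$. By (W4) and the $K^S$-invariance of $\eta$, the restriction has the form $r_i(\eta)\otimes\kappa_{\phi_y}$. Here $r_i(\eta)$ is a locally constant function on $M(\QQ_S)$ that is $G_0(\QQ_S)$-equivariant and $\Delta$-invariant. Since $\eta\in J_S\Pi$, the element $\Nm(t(\mu))$ stays in a compact subset of $\QQ_S^\times$ on the support of $r_i(\eta)$. So this support is compact in $\Delta\backslash E_S^\times$.

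The group $\Delta$ acts freely and properly on the totally disconnected space $E_S^\times$. Hence, by (W2), summation over $\Delta$ identifies $(J_S\omega_i\otimes k)_\Delta$ with the space of all such functions. We obtain a map $r=(r_i):J_S\Pi^{K^S}\to J_S\Theta$. Formula \eqref{Periodize} and the supports of the vectors $\phi_y$ show that $r\circ J_S\theta$ is the identity.

It remains to see that $r$ is injective. Suppose that $r(\eta)=0$. Using the action of $M(\ZZ_{(\ell)})$, we get $c_m(\mu\eta)=0$ for all admissible $m$ and all $\mu\in M(\A)$ such that $m\Nm(t(\mu))$ is a unit outside $S$. We claim that the same holds for all admissible $m$ and all $\mu$. We argue by induction on the number of primes $q\notin S$ at which $m\Nm(t(\mu))$ is not a unit. Pick one such prime $q$, and let $\mu^q$ be the component of $\mu$ away from $q$. Let $\alpha:\Pi\to\rho_{m,q}\otimes k$ be the composite of $c_m\circ\mu^q$ with any linear form on the other tensor factors of $\rho_m\otimes k$. By Proposition \ref{RankAll} and the induction hypothesis, Proposition \ref{Newform} applies to $\alpha$ and $\eta$. This proves the claim. Now $\eta=0$ by Proposition \ref{Expansion}.
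\end{proof}

\begin{Theorem}\label{ThetaMain}
The map $\theta:\Theta\to\Pi^{K^S}$ is an isomorphism.
\end{Theorem}
\begin{proof}
We show by descending induction on $S'\subset S$ that $J_{S'}\theta$ is an isomorphism. The case $S'=S$ is Proposition \ref{Depleted}. Let $q\in S\setminus S'$, and assume the claim for $S'\cup\{q\}$. Then $J_q$ kills the kernel and the cokernel of $J_{S'}\theta$, so $G(\QQ_q)$ acts trivially on both. By Proposition \ref{Flat}, the Koszul complex of $(s_1-1,s_2-1)$ on $J_{S'}\Theta$ is exact in positive homological degrees. In particular $s_1-1$ is injective, so the kernel is zero.

We may thus view $J_{S'}\Theta$ as a submodule of $J_{S'}\Pi^{K^S}$. Take $\eta$ in the latter. The vectors $\eta_j=(s_j-1)\eta$ lie in $J_{S'}\Theta$ and satisfy $(s_2-1)\eta_1=(s_1-1)\eta_2$. So $\eta_1=(s_1-1)\eta'$ for some $\eta'\in J_{S'}\Theta$. The stabilizer of $\eta-\eta'$ in $G(\QQ_q)$ is open and contains $s_1$, so it is the whole group. In particular $\eta-\eta'$ is fixed by $Z(\QQ_q)$, and all its coefficients $c_m$ vanish. By Proposition \ref{Expansion}, $\eta=\eta'$.
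\end{proof}

\begin{proof}[Proof of Theorem \ref{ThetaIntro}]
The image of $\theta$ is contained in $\varinjlim_jH^0(\Xb(N^j)_k,\Omega^1)$, which is contained in $\Pi^{K^S}$. So the isomorphism follows from Theorem \ref{ThetaMain}. A form of level $N$ is thus the reduction of a theta series of some level $N^j$. We average this series over $\Gamma(N)/\Gamma(N^j)$, whose order is prime to $\ell$, and obtain a lift of level $N$.
\end{proof}

\subsection{Vanishing of torsion}

\begin{proof}[Proof of Theorem \ref{MainIntro}]
Theorem \ref{ThetaIntro} applies to every geometric component of $\Mb(N)$ and to every isomorphism $\CC\simeq\overline{\QQ}_\ell$. By Proposition \ref{Comparison}(2), the quotient $H^2(\Mb(N)_{\overline\QQ},\ZZ_\ell)[\ell]$ of $\mathbf H$ is therefore unramified at all places above $\ell$. It is zero by Theorem \ref{Ramified}. By the universal coefficient theorem, $H_1(\Xb(N),\ZZ)$ has no $\ell$-torsion.

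The kernel of the surjection $H_1(\Gamma(N),\ZZ)\to H_1(\Xb(N),\ZZ)$ is generated by the centers of the cusp groups. These are lattices in Heisenberg groups. Since $L$ is self-dual and $E$ is unramified at $\ell$, the commutator subgroup of each cusp group has finite index prime to $\ell$ in its center. So the kernel is finite of order prime to $\ell$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorIntro}]
Part (1) follows from Theorem \ref{MainIntro} by the transfer. For (2), the torsion of the N\'eron--Severi group is that of $H^2(\Xb(N),\ZZ)$, and the fundamental group of the Albanese variety is $H_1(\Xb(N),\ZZ)$ modulo torsion.

For (3), let $j$ be the inclusion of $\calM(N)_\FF$ in its minimal compactification. Each nonbasic Ekedahl--Oort stratum $Y$ of the latter is affine, of dimension at least three, and smooth away from the cusps. By duality and Artin vanishing, $H^i_c(Y,Rj_*\FF_\ell)=0$ for $i\leq2$. So $H^1(\calM(N)_\FF,\FF_\ell)\simeq H^1(\calM^{\rm ss},\FF_\ell)$. The left side equals $H^1(\calM(N)(\CC),\FF_\ell)$, because $\Mb(N)$ and its boundary are smooth and proper at $p$. The claim now follows from Theorem \ref{MainIntro}.
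\end{proof}

\begin{thebibliography}{SGA2}
\bibitem[BMM]{BMM} N. Bergeron, J. Millson and C. Moeglin, \emph{The Hodge conjecture and arithmetic quotients of complex balls}, Acta Math. 216 (2016).
\bibitem[BW]{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.
\bibitem[Box]{Box} G. Boxer, \emph{Torsion in the coherent cohomology of Shimura varieties and Galois representations}, thesis, Harvard, 2015, arXiv:1507.05922.
\bibitem[Boy]{Boy} P. Boyer, \emph{Sur la torsion dans la cohomologie des vari\'et\'es de Shimura de Kottwitz--Harris--Taylor}, J. Inst. Math. Jussieu 18 (2019).
\bibitem[BuW]{BuW} O. B\"ultel and T. Wedhorn, \emph{Congruence relations for Shimura varieties associated to some unitary groups}, J. Inst. Math. Jussieu 5 (2006).
\bibitem[CS]{CS} A. Caraiani and P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).
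\bibitem[Car]{Car} X. Caruso, \emph{Conjecture de l'inertie mod\'er\'ee de Serre}, Invent. Math. 171 (2008).
\bibitem[dSG]{dSG} E. de Shalit and E. Goren, \emph{A theta operator on Picard modular forms modulo an inert prime}, Res. Math. Sci. 3 (2016).
\bibitem[EG]{EG} M. Emerton and T. Gee, \emph{$p$-adic Hodge-theoretic properties of \'etale cohomology with mod $p$ coefficients, and the cohomology of Shimura varieties}, Algebra Number Theory 9 (2015).
\bibitem[FC]{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem[FL]{FL} J.-M. Fontaine and G. Laffaille, \emph{Construction de repr\'esentations $p$-adiques}, Ann. Sci. \'Ec. Norm. Sup. 15 (1982).
\bibitem[FM]{FM} J.-M. Fontaine and W. Messing, \emph{$p$-adic periods and $p$-adic \'etale cohomology}, Contemp. Math. 67 (1987).
\bibitem[GS]{GS} W. T. Gan and G. Savin, \emph{On minimal representations definitions and properties}, Represent. Theory 9 (2005).
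\bibitem[GR]{GR} S. Gelbart and J. Rogawski, \emph{$L$-functions and Fourier--Jacobi coefficients for the unitary group $U(3)$}, Invent. Math. 105 (1991).
\bibitem[GK]{GK} W. Goldring and J.-S. Koskivirta, \emph{Strata Hasse invariants, Hecke algebras and Galois representations}, Invent. Math. 217 (2019).
\bibitem[SGA2]{SGA2} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.
\bibitem[HT]{HT} M. Harris and R. Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Studies 151, 2001.
\bibitem[HLS]{HLS} Q. He, Y. Luo and Y. Shi, \emph{The basic locus of ramified unitary Shimura varieties of signature $(n-1,1)$ at maximal vertex level}, preprint, 2025.
\bibitem[Hid]{Hida} H. Hida, \emph{$p$-adic automorphic forms on Shimura varieties}, Springer, 2004.
\bibitem[How]{How} B. Howard, \emph{Complex multiplication cycles and Kudla--Rapoport divisors, II}, Amer. J. Math. 137 (2015).
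\bibitem[Howe]{Howe} R. Howe, \emph{On a notion of rank for unitary representations of the classical groups}, in Harmonic analysis and group representations, Liguori, 1982.
\bibitem[Iha]{Iha} Y. Ihara, \emph{On modular curves over finite fields}, in Discrete subgroups of Lie groups and applications to moduli, Oxford Univ. Press, 1975.
\bibitem[Kat]{Katz} N. Katz, \emph{A result on modular forms in characteristic $p$}, Lecture Notes in Math. 601, 1977.
\bibitem[Ka1]{Kaz1} D. Kazhdan, \emph{Some applications of the Weil representation}, J. Analyse Math. 32 (1977).
\bibitem[Ka2]{Kaz2} D. Kazhdan, \emph{The minimal representation of $D_4$}, Progr. Math. 92, 1990.
\bibitem[Lan]{Lan} K.-W. Lan, \emph{Arithmetic compactifications of PEL-type Shimura varieties}, Princeton Univ. Press, 2013.
\bibitem[LS]{LS} K.-W. Lan and J. Suh, \emph{Vanishing theorems for torsion automorphic sheaves on general PEL-type Shimura varieties}, Adv. Math. 242 (2013).
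\bibitem[Liu]{Liu} Y. Liu, \emph{Fourier--Jacobi cycles and arithmetic relative trace formula}, Camb. J. Math. 9 (2021).
\bibitem[Man]{Man} E. Mantovan, \emph{On the cohomology of certain PEL-type Shimura varieties}, Duke Math. J. 129 (2005).
\bibitem[MVW]{MVW} C. Moeglin, M.-F. Vign\'eras and J.-L. Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291, 1987.
\bibitem[PR]{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.
\bibitem[Pra]{Pra} G. Prasad, \emph{Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits}, Bull. Soc. Math. France 110 (1982).
\bibitem[PrR]{PrR} G. Prasad and A. Rapinchuk, \emph{Developments on the congruence subgroup problem after the work of Bass, Milnor and Serre}, arXiv:0809.1622.
\bibitem[RTW]{RTW} M. Rapoport, U. Terstiege and S. Wilson, \emph{The supersingular locus of the Shimura variety for $GU(1,n-1)$ over a ramified prime}, Math. Z. 276 (2014).
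\bibitem[SS]{SS} J.-P. Serre and H. Stark, \emph{Modular forms of weight $1/2$}, Lecture Notes in Math. 627, 1977.
\bibitem[Shi]{Shi} G. Shimura, \emph{Automorphic forms and the periods of abelian varieties}, J. Math. Soc. Japan 31 (1979).
\bibitem[Vol]{Vol} I. Vollaard, \emph{The supersingular locus of the Shimura variety for $GU(1,s)$}, Canad. J. Math. 62 (2010).
\bibitem[VW]{VW} I. Vollaard and T. Wedhorn, \emph{The supersingular locus of the Shimura variety of $GU(1,n-1)$ II}, Invent. Math. 184 (2011).
\bibitem[Wu]{Wu} H. Wu, \emph{The supersingular locus of unitary Shimura varieties with exotic good reduction}, thesis, Duisburg--Essen, 2016.
\bibitem[ZZ]{ZZ} I. Zachos and Z. Zhao, \emph{The basic locus of regular ramified unitary Rapoport--Zink spaces at vertex-stabilizer level}, preprint, 2025.
\end{thebibliography}
\end{document}
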